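\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rug}{\mathcal{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Uniformization of fractal surfaces by Rickman rugs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study metric surfaces that cannot be parametrized quasisymmetrically by
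smooth ones because their conformal dimension exceeds two. We show that an
Ahlfors $Q$-regular, linearly locally contractible compact surface has
conformal dimension $Q$ if and only if one of its weak tangents is
bi-Lipschitz equivalent to \emph{Rickman's rug}, the product of a line and a
snowflaked line. This follows from a rectifiability theorem: all of the
$Q$-modulus of such a surface is carried by bi-Lipschitz pieces of the rug.
We also characterize the conformal dimension of any doubling, linearly locally
contractible compact surface, attained or not, in terms of measures on its
weak tangents.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Which metric surfaces are quasisymmetrically equivalent to smooth ones, and
what do the others look like? The first half of this question is the
\emph{quasisymmetric uniformization problem}. This paper concerns the second
half. Definitions are collected in Section~\ref{sec:prelim}.

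Surfaces of locally finite Hausdorff $2$-measure are by now well understood.
Bonk and Kleiner \cite{BK02} proved that an Ahlfors $2$-regular, linearly
locally contractible (LLC) sphere is quasisymmetric to the round sphere.
Rajala \cite{Raj17} characterized the surfaces with a quasiconformal
parametrization, and a weaker parametrization exists without any further
hypothesis \cite{MW,NR}.

A fractal surface can sometimes be brought into this setting by a change of
metric. Rajala, Rasimus and Romney \cite{RRR}, following \cite{DS90,LRR18}, do
so with a measure $\nu$, assigning to a ball $B$ the length $\nu(B)^{1/2}$.
The basic obstruction to a quasisymmetric change of this kind is the
\emph{conformal dimension} $\Cdim X$, the infimum of the dimensions of the
Ahlfors regular spaces quasisymmetric to $X$. For a surface it is at least
$2$. If the infimum is attained and equals $2$, the Bonk--Kleiner theorem
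applies. For larger values there has been no description of the minimizers in
general.

There is one classical example for each $Q>2$. \emph{Rickman's rug} $\Rug_Q$
is $\R^2$ with the metric
\[
d_Q\big((x,y),(x',y')\big)=\max\big\{|x-x'|,\ |y-y'|^{1/(Q-1)}\big\};
\]
see \cite{Tuk81}. It is Ahlfors $Q$-regular, and $\Cdim\Rug_Q=Q$ by Tyson's
theorem \cite{Tys00}. Our first main result says that, infinitesimally, it is
the only example.

\begin{theorem}\label{thm:tangent}
Let $X$ be a compact, Ahlfors $Q$-regular, LLC surface, where $Q\ge2$. Then
$\Cdim X=Q$ if and only if some weak tangent of $X$ is bi-Lipschitz equivalent
to $\Rug_Q$.
\end{theorem}

For instance, if $Q>2$ and the metric of $X$ is a length metric, then its
dimension can always be lowered by a quasisymmetric map.

Earlier results for $Q>2$ rely on dynamics. Bonk and Kleiner \cite{BK05}
showed that the boundary sphere of a hyperbolic group cannot attain a conformal
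dimension larger than $2$. (Cannon's conjecture, which motivated their work,
is now proved in the preprint \cite{OAI}.) Ha\"issinsky and Pilgrim
\cite{HP14} showed that a coarse expanding conformal map of the sphere which
attains its conformal dimension is conjugate to a rational map or to a
Latt\`es-type example. Their proof produces a foliation of a tangent, and then
uses invariance under the map. Theorem~\ref{thm:tangent} assumes no symmetry,
and it identifies the metric up to bi-Lipschitz equivalence.

By a theorem of Keith and Laakso \cite{KL04}, a minimizer has a weak tangent
with a path family of positive modulus. In Section~\ref{sec:pieces} we show
that such a family exists only where the surface is a rug.

\begin{theorem}\label{thm:rect}
Let $X$ be an Ahlfors $Q$-regular, LLC surface, where $Q\ge2$. There is a set
$X_1\subset X$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
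\item $X_1$ is a countable union of compact sets, each of which admits a
bi-Lipschitz embedding into $\Rug_Q$.
\item The rectifiable paths with positive length in $X\setminus X_1$ form a
family of $Q$-modulus zero.
\item At $\Ha^Q$-almost every point of $X_1$, every tangent of $X$ is
bi-Lipschitz equivalent to $\Rug_Q$.
\end{enumerate}
\end{theorem}

The closest result is due to David and Kleiner \cite{DK19}, who proved that
\emph{two} independent families of curves force a measure on an LLC surface to
be $2$-rectifiable. Theorem~\ref{thm:rect} describes the surface when there is
only one family. For $Q=2$ rectifiability is already known \cite{Dav16}.

To prove Theorem~\ref{thm:rect}, we choose a path at random from the family and
let $v(z)$ be the probability that it passes below $z$. This is an analog of
the conjugate function in \cite{Raj17}. At almost every point, $v$ is H\"older
continuous with exponent $Q-1$, which exceeds $1$ when $Q>2$. Together with a
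distance function it defines a map of degree one into the rug, and we show that
this map has bi-Lipschitz pieces. The use of degree to find such pieces is
borrowed from \cite{Dav16} and the works cited there. The results of
\cite{Dav16} do not apply directly, since our map need not be Lipschitz.

The function $v$ survives when the conformal dimension is not attained. We call
a function \emph{$q$-dominated} if its oscillation on small balls $B$ is at
most $\nu(\Lambda B)^{1/q}$ for some finite measure $\nu$ and some
$\Lambda\ge1$ (Definition~\ref{def:dom}). This replaces the exponent $1/2$ of
\cite{RRR} by $1/q$. In Section~\ref{sec:conj} we prove our last main result.

\begin{theorem}\label{thm:conj}
Let $X$ be a compact, doubling, LLC surface. Let $q(X)$ be the infimum of all
$q>1$ such that a domain in some weak tangent of $X$ carries a nonconstant
$q$-dominated function. Then
\[
\frac1{\Cdim X}+\frac1{q(X)}=1.
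\]
\end{theorem}

Thus the conformal dimension exceeds $2$ exactly when, in some weak tangent, a
measure dominates a nonconstant function with an exponent $q<2$. The proof
combines the description of $\Cdim X$ by combinatorial modulus
\cite{CP13,Mur23} with the planar duality between paths and separating
functions, familiar for $p=2$ from \cite{CFP94}.

Section~\ref{sec:exm} contains two applications and two examples.
\begin{enumerate}
\item[5.1.] A quasi-self-similar LLC sphere that attains its conformal
dimension is quasisymmetric to the round sphere, or contains an open piece of a
rug. If its local patterns recur everywhere, only the first case occurs. This
extends \cite{BK05} to spheres with no group action.
\item[5.2.] A quasisymmetrically homogeneous LLC plane that attains its
conformal dimension $Q$ is globally quasisymmetric to $\Rug_Q$.
\item[5.3.] For each $Q>2$ there is a quasi-self-similar sphere that attains
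conformal dimension $Q$.
\item[5.4.] A minimizer may have no open subset bi-Lipschitz equivalent to an
open subset of the rug. So tangents and measurable pieces cannot be replaced by
bi-Lipschitz charts in Theorems \ref{thm:tangent} and~\ref{thm:rect}.
\end{enumerate}

\section{Weak tangents and dominated functions}\label{sec:prelim}

A \emph{surface} is a complete metric space homeomorphic to a connected
$2$-manifold without boundary. All our surfaces are doubling, so their closed
balls are compact. We write $B(x,r)$ and $\overline B(x,r)$ for open and closed
balls, and $\Lambda B=B(x,\Lambda r)$ if $B=B(x,r)$. The oscillation of $v$ on
$A$ is $\osc_Av=\sup_Av-\inf_Av$. Lebesgue outer measure on $\R^2$ is denoted
by $|\cdot|$, and $p'=p/(p-1)$.

A space $X$ is \emph{Ahlfors $Q$-regular} if $\Ha^Q(B(x,r))$ is comparable to
$r^Q$, uniformly for $x\in X$ and $0<r\le\diam X$. In that case we write
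$\mu=\Ha^Q$. It is \emph{LLC} if there are $L\ge2$ and $r_0>0$ such that every
ball $B$ of radius less than $r_0$ is contractible in $LB$. In particular, any
two points of $B$ are then joined by a path in $LB$. For spheres, LLC is
equivalent to linear local connectedness \cite[Lemma 2.5]{BK02}.

An embedding $f$ is \emph{$\eta$-quasisymmetric}, where $\eta$ is a
homeomorphism of $[0,\infty)$, if $d(x,y)\le t\,d(x,z)$ implies
$d(f(x),f(y))\le\eta(t)\,d(f(x),f(z))$. We say that $X$ \emph{attains} its
conformal dimension $Q$ if it is quasisymmetric to an Ahlfors $Q$-regular
space.

The ball of radius $r$ in $\Rug_Q$ is a rectangle of area $4r^Q$. Translations
are isometries of $\Rug_Q$, and the maps $(x,y)\mapsto(tx,t^{Q-1}y)$ are
similarities.

A \emph{weak tangent} of $X$ is a pointed Gromov--Hausdorff limit of spaces
$(X,d/r_n,x_n)$ with $0<r_n\le\diam X$. It is a \emph{tangent at $x$} if
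$x_n=x$ and $r_n\to0$. We use the following facts for doubling surfaces.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} A tangent of a weak tangent of $X$ is a weak tangent of $X$.
Weak tangents of an Ahlfors $Q$-regular space are Ahlfors $Q$-regular
\cite[Chapters 8 and 9]{DS97}.
\item\label{T2} If $X$ is quasisymmetric to $Y$, then each weak tangent of $X$
is quasisymmetric to a weak tangent of $Y$ \cite[Section 2.4]{KL04}.
\item\label{T3} Weak tangents of a compact, doubling, LLC surface are LLC
surfaces \cite[Sections 1.1 and 2]{Dav16}.
\end{enumerate}

The \emph{$Q$-modulus} of a path family $\Gamma$ in an Ahlfors $Q$-regular
space is $\Mod_Q\Gamma=\inf\int\rho^Q\,d\mu$. The infimum is over the Borel
functions $\rho\ge0$ with $\int_\gamma\rho\,ds\ge1$ for all locally rectifiable
$\gamma\in\Gamma$. We need two results about it.

\begin{theorem}[{\cite[Corollary 1.0.2]{KL04}}]\label{thm:KL}
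Let $X$ be a complete Ahlfors $Q$-regular space with $\Cdim X=Q>1$. Then some
weak tangent of $X$ carries a family of nonconstant paths of positive
$Q$-modulus.
\end{theorem}

\begin{theorem}[{\cite[Sections 5 and 7]{ADS15}}]\label{thm:ADS}
Let $X$ be a complete Ahlfors $Q$-regular space, $Q>1$. Let
$\Gamma\subset C([0,1],X)$ be a Borel set of nonconstant Lipschitz paths, all
contained in one ball, with $\Mod_Q\Gamma>0$. Then there are a Borel
probability measure $P$ concentrated on $\Gamma$ and a function
$g\in L^{Q'}(\mu)$, $g\ge0$, such that
\begin{equation}\label{eq:bary}
\int\!\!\int_\gamma\rho\,ds\,dP(\gamma)=\int_X\rho\,g\,d\mu
\quad\text{for all Borel }\rho\ge0.
\end{equation}
\end{theorem}

\begin{definition}\label{def:dom}
Let $U$ be a domain with compact closure in a surface, and let $q>1$. A
continuous function $v\colon U\to\R$ is \emph{$q$-dominated} if there are a
finite Borel measure $\nu$ on $U$ and $\Lambda\ge1$ such that
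\[
\osc_Bv\le\nu(\Lambda B)^{1/q}
\]
for all balls $B$ of sufficiently small radius with $\Lambda B\subset U$.
\end{definition}

The model example is the coordinate $y$ on a bounded domain in $\Rug_Q$. Its
oscillation on a ball of radius $r$ is $2r^{Q-1}\le(4r^Q)^{1/Q'}$, so it is
$Q'$-dominated by Lebesgue measure.

\begin{lemma}\label{lem:inv}
Let $f\colon O\to O'$ be an $\eta$-quasisymmetric homeomorphism between open
subsets of surfaces. If $v$ is $q$-dominated on $U$ and $\overline U\subset O$,
then $v\circ f^{-1}$ is $q$-dominated on $f(U)$.
\end{lemma}

\begin{proof}
Put $\Lambda'=\eta(4\Lambda)+1$. Let $B'$ be a small ball centered at $f(x)$
with $\Lambda'B'\subset f(U)$. Set $r=\sup\{d(x,y):f(y)\in B'\}$ and
$B=B(x,2r)$. Then $f^{-1}(B')\subset B$. By compactness of $\overline U$, the
radius $r$ is uniformly small and $\Lambda B\subset O$. There is $y$ with
$f(y)\in B'$ and $d(x,y)\ge r/2$, so quasisymmetry gives
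$f(\Lambda B)\subset\Lambda'B'$. Hence $\Lambda B\subset U$ and
$\osc_{B'}v\circ f^{-1}\le(f_*\nu)(\Lambda'B')^{1/q}$.
\end{proof}

\begin{lemma}\label{lem:dim}
If a domain in an Ahlfors $s$-regular surface carries a nonconstant
$p'$-dominated function $v$, then $s\ge p$.
\end{lemma}

\begin{proof}
Choose a closed topological disk $D$ in the domain on which $v$ is nonconstant,
and let $I$ be the interior of the interval $v(D)$. For $t\in I$, the set
$D\cap\{v=t\}$ separates $D$. It therefore contains a continuum of some
diameter $\ell(t)>0$.

For small $\e$, let $B_i$ be the balls of radius $\e$ centered on a maximal
$\e$-separated subset of $D$. There are at most $C\e^{-s}$ of them, and the
balls $\Lambda B_i$ have bounded overlap. Let $N_\e(t)$ be the number of $i$
with $\inf_{B_i}v\le t\le\sup_{B_i}v$. Then $\e N_\e(t)\ge\ell(t)/2$. On the
other hand, H\"older's inequality gives
\[
\int_I\e N_\e(t)\,dt\le\e\sum_i\osc_{B_i}v
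\le C\e^{1-s/p}\Big(\sum_i\nu(\Lambda B_i)\Big)^{1/p'}\le C'\e^{1-s/p}.
\]
By Fatou's lemma the left side does not tend to $0$ as $\e\to0$. Thus $s\ge p$.
\end{proof}

\begin{corollary}\label{cor:lower}
Let $X$ be a compact, doubling, LLC surface. If a domain in a weak tangent of
$X$ carries a nonconstant $p'$-dominated function, then $\Cdim X\ge p$.
\end{corollary}

\begin{proof}
Suppose that $X$ is quasisymmetric to an Ahlfors $s$-regular space. By
\ref{T1}--\ref{T3}, the weak tangent is quasisymmetric to an Ahlfors
$s$-regular surface. Now apply Lemmas \ref{lem:inv} and~\ref{lem:dim}.
\end{proof}

\section{Bi-Lipschitz pieces of the rug}\label{sec:pieces}

This section is devoted to Theorems \ref{thm:rect} and \ref{thm:tangent}. Let
$X$ be an Ahlfors $Q$-regular, LLC surface, with $Q\ge2$. We first show that a
map into the rug has bi-Lipschitz pieces if it has nonzero degree and its
second coordinate satisfies an integral bound. We then construct such a map
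from a path family.

Below, $\deg$ is the Brouwer degree, computed in a fixed chart. The
\emph{index} of $F$ at a point $x$ that is isolated in its fiber is
$\deg(F,O,F(x))$, where $O$ is any small neighborhood of $x$.

\begin{proposition}\label{prop:pieces}
Let $D\subset X$ be a closed topological disk with interior $\Omega$. Let
$F=(u,v)\colon D\to\R^2$ be continuous, with $u$ $1$-Lipschitz. Suppose that
there are $\Lambda\ge1$, $r_1>0$ and a nonnegative $g\in L^1(\Omega,\mu)$ such
that
\begin{equation}\label{eq:osc}
\osc_Bv\le\frac1r\int_{\Lambda B}g\,d\mu
\end{equation}
for all balls $B$ of radius $r<r_1$ with $\Lambda B\subset\Omega$. Then the
following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|F(S)|\le C_0\int_Sg\,d\mu$ for all Borel sets $S\subset\Omega$, where
$C_0$ depends only on $\Lambda$ and $X$.
\item Let $W\subset\R^2\setminus F(\partial D)$ be an open set on which
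$\deg(F,\Omega,\cdot)\ne0$. Then there are countably many compact sets
$A_j\subset\Omega$ such that each $F\colon A_j\to\Rug_Q$ is a bi-Lipschitz
embedding and $|W\setminus\bigcup_jF(A_j)|=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $O\subset\Omega$ be open. By the basic covering theorem
\cite[Theorem 1.2]{Hei01}, we can cover $O$ by balls $B_i=B(x_i,\rho_i)$ with
\[
x_i\in O,\qquad \rho_i=\min\{\dist(x_i,X\setminus O),r_1\}/(2\Lambda),
\]
such that the balls $\frac15B_i$ are disjoint. The balls $\Lambda B_i$ lie in
$O$ and have bounded overlap. The set $F(B_i)$ lies in a rectangle with sides
$2\rho_i$ and $\osc_{B_i}v$. Summing \eqref{eq:osc} proves (i) for open sets,
and outer regularity gives the general case. In particular, $F$ maps $\mu$-null
sets to null sets. We prove (ii) in three steps.

\emph{Step 1: points of nonzero index.} For each $n$, partition $\Omega$ into
countably many Borel sets $S$ of diameter less than $1/n$. Their images are
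analytic, hence measurable, and by (i) the function $N_n=\sum_S\chi_{F(S)}$ has
integral at most $C_0\|g\|_1$. If $w$ has infinitely many preimages in
$\Omega$, then $N_n(w)\to\infty$. By Fatou's lemma, almost every $w\in W$ has a
finite fiber. The indices at the points of such a fiber add up to
$\deg(F,\Omega,w)$, so one of them is nonzero.

For integers $k>1/r_1$, let $Z_k$ be the set of points $x$ such that
$B(x,2\Lambda/k)\subset\Omega$ and
\begin{enumerate}[label=(\arabic*)]
\item $x$ is the only preimage of $F(x)$ in $\overline B(x,1/k)$;
\item the index of $F$ at $x$ is nonzero;
\item $\int_{B(x,\Lambda r)}g\,d\mu\le kr^Q$ for all $r\le1/k$.
\end{enumerate}
Condition (1) defines a $G_\delta$ set, on which the index is locally constant,
and (3) is a closed condition. So $Z_k$ is a Borel set. By the maximal function
theorem, $\mu$-almost every point satisfies (3) for all large $k$. Therefore
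the sets $F(Z_k)$ cover almost all of $W$.

\emph{Step 2: reduction to a compact set.} Up to a $\mu$-null set, $Z_k$ is a
countable union of compact sets $A$ of diameter less than $1/(2k)$. Fix one of
them. By (1), $F$ is injective on $A$. By (3) and \eqref{eq:osc}, with
$K=k^{1/(Q-1)}$,
\begin{equation}\label{eq:lip}
d_Q(F(x),F(z))\le K\,d(x,z)\quad\text{for }x\in A,\ z\in B(x,1/k).
\end{equation}
The set function $S\mapsto|F(S)|$ is a measure on the Borel subsets of $A$, and
it is absolutely continuous with respect to $\mu$. The set where its density
vanishes has null image. After decomposing $A$ once more into compact sets, we
may thus assume that for some $c>0$
\begin{equation}\label{eq:meas}
|F(S)|\ge c\,\mu(S)\quad\text{for all Borel }S\subset A.
\end{equation}

\emph{Step 3: the lower bound.} We claim that there is $\delta>0$ such that, if
$x\in A$ is a density point of $A$, then
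\begin{equation}\label{eq:lower}
d_Q(F(x),F(y))\ge\delta\,d(x,y)\quad\text{for all }y\in A
\text{ close enough to }x.
\end{equation}
Suppose that \eqref{eq:lower} fails for a point $y\in A$ at small distance
$\rho>0$ from $x$. Let $0<t<\rho$. By (1) and (2) at $x$, we have
$\deg(F,B(x,t),F(x))\ne0$. By (1) at $y$, the point $F(y)$ is not in
$F(\overline B(x,t))$, so $\deg(F,B(x,t),F(y))=0$. Consequently the line
segment from $F(x)$ to $F(y)$ meets $F(\partial B(x,t))$. Balls in $\Rug_Q$ are
convex, so we obtain a point $z_t$ with
\[
d(x,z_t)=t,\qquad d_Q(F(x),F(z_t))<\delta\rho.
\]

Let $N=\lfloor1/(4\delta)\rfloor$, and consider the balls
$B_i=B(z_{t_i},\delta\rho)$ with $t_i=3i\delta\rho$, $1\le i\le N$. They are
disjoint and lie in $B(x,\rho)$. Since $x$ is a density point, for small $\rho$
we have
\[
\mu(A\cap B_i)\ge\tfrac12\mu(B_i)\ge c_1(\delta\rho)^Q
\]
for every $i$, where $c_1>0$ depends only on $X$. By \eqref{eq:lip}, applied at
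the points of $A\cap B_i$, the set $F(A\cap B_i)$ lies in the $d_Q$-ball of
radius $(K+1)\delta\rho$ about $F(x)$. These $N$ sets are disjoint, because $F$
is injective on $A$. Now \eqref{eq:meas} yields
\[
Ncc_1(\delta\rho)^Q\le4(K+1)^Q(\delta\rho)^Q.
\]
This is false if $\delta$ is small in terms of $c$, $c_1$, $K$ and $Q$, which
proves the claim.

The points $x\in A$ at which the inequality in \eqref{eq:lower} holds for all
$y\in A\cap B(x,1/j)$ form a compact set. As $j$ varies, these sets cover
$\mu$-almost all of $A$. Divide the $j$th set into finitely many compact sets
of diameter less than $1/j$. On each of these $F$ is bi-Lipschitz, by
\eqref{eq:lip} and \eqref{eq:lower}. Every set that we have discarded has null
image, so (ii) follows.
\end{proof}

\begin{proposition}\label{prop:main}
Let $E\subset X$ be a Borel set, and suppose that the rectifiable paths with
positive length in $E$ form a family of positive $Q$-modulus. Then there is a
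compact set $A\subset X$ with $\mu(A\cap E)>0$ that admits a bi-Lipschitz
embedding into $\Rug_Q$.
\end{proposition}

\begin{proof}
Let $C_0$ be the constant of Proposition~\ref{prop:pieces} for $\Lambda=2L$,
and fix $\e<1/(6C_0)$.

\emph{Step 1: a random arc.} Let $\Gamma$ be the Borel set of injective
Lipschitz paths $\alpha\colon[0,1]\to X$ such that
\begin{equation}\label{eq:mostly}
\int_\alpha\chi_{X\setminus E}\,ds\le\e\,d(\alpha(0),\alpha(1)).
\end{equation}
Let $\gamma$ be a path with positive length in $E$, parametrized by arc length.
Almost every $s\in\gamma^{-1}(E)$ is a density point of $\gamma^{-1}(E)$ at
which $d(\gamma(s),\gamma(s+h))/h\to1$ as $h\to0^+$. So $\gamma$ has a subpath
with distinct endpoints that satisfies the inequality \eqref{eq:mostly}. The
image of this subpath contains an arc $\alpha$ with the same endpoints. Then
$\alpha\in\Gamma$, and $\int_\alpha\rho\,ds\le\int_\gamma\rho\,ds$ for every
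Borel $\rho\ge0$. It follows that $\Mod_Q\Gamma>0$. By countable subadditivity,
the same holds for the members of $\Gamma$ that lie in some fixed ball.
Theorem~\ref{thm:ADS} now provides a probability measure $P$ on $\Gamma$.

\emph{Step 2: a quadrilateral.} Choose $\alpha_0\in\Gamma$ in the support of
$P$. Set $r=d(\alpha_0(0),\alpha_0(1))$ and $u=d(\alpha_0(0),\cdot)$. By the
Schoenflies theorem, some neighborhood of $\alpha_0$ can be identified with
$\R^2$ so that $\alpha_0(t)=(t,0)$. For small $h>0$, the quadrilateral
$D=[h,1-h]\times[-h,h]$ satisfies $u<r/3$ on its left side and $u>2r/3$ on its
right side.

Let $\mathcal N$ be a neighborhood of $\alpha_0$ in $C([0,1],X)$ so small that
each $\alpha\in\mathcal N$ stays in $\R\times(-h,h)$, starts to the left of
$D$, ends to the right of $D$, and satisfies
\[
r/2\le d(\alpha(0),\alpha(1))\le2r.
\]
Each such $\alpha$ avoids the top and bottom sides of $D$ and separates them in
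$D$. Replace $P$ by its normalized restriction to $\mathcal N$. Then
\eqref{eq:bary} still holds, with a new function $g\in L^{Q'}(\mu)$, and
\eqref{eq:mostly} gives
\begin{equation}\label{eq:outside}
\int_{X\setminus E}g\,d\mu\le2\e r.
\end{equation}

\emph{Step 3: the second coordinate.} For $z\in D$, let $v(z)$ be the
$P$-measure of the set of $\alpha$ that meet every path in $D$ from $z$ to the
bottom side. This set is closed in $C([0,1],X)$, so $v$ is well defined. We
have $v=0$ on the bottom side and $v=1$ on the top side.

Let $\sigma$ be a path in $D$ from $z$ to $z'$. If $\alpha$ avoids $\sigma$,
then it is counted in $v(z)$ if and only if it is counted in $v(z')$. Hence
\begin{equation}\label{eq:vpath}
|v(z)-v(z')|\le P(\alpha\text{ meets }\sigma).
\end{equation}
If $s<r/8$ and $\alpha\in\mathcal N$ meets $B(x,s)$, then $\alpha$ has length
at least $s$ in $B(x,2s)$. By \eqref{eq:bary}, H\"older's inequality and
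Ahlfors regularity,
\begin{equation}\label{eq:hit}
P(\alpha\text{ meets }B(x,s))\le\frac1s\int_{B(x,2s)}g\,d\mu
\le C\|g\|_{L^{Q'}(B(x,2s))}.
\end{equation}
The right side tends to $0$ with $s$. Since $D$ is locally path connected,
\eqref{eq:vpath} shows that $v$ is continuous on $D$. Moreover, two points of a
small ball $B$ are joined by a path in $LB$. So \eqref{eq:vpath} and the first
inequality in \eqref{eq:hit} give \eqref{eq:osc} with $\Lambda=2L$.

\emph{Step 4: conclusion.} Let $F=(u,v)$ and $W=(r/3,2r/3)\times(0,1)$. The
four sides of $D$ are mapped into the half-planes $\{x<r/3\}$, $\{x>2r/3\}$,
$\{y\le0\}$ and $\{y\ge1\}$. Thus $F$ has degree $\pm1$ at each point of $W$.
Let $A_j$ be the sets given by Proposition~\ref{prop:pieces}. By part (i) of
that proposition and \eqref{eq:outside},
\[
|F(\Omega\setminus E)|\le2C_0\e r<r/3=|W|.
\]
Therefore $|F(A_j\cap E)|>0$ for some $j$, and then $\mu(A_j\cap E)>0$.
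\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
Fix a finite measure with the same null sets as $\mu$. Among the sets that
satisfy (a), choose $X_1$ of maximal measure. This is possible because the
class is closed under countable unions. If (b) failed,
Proposition~\ref{prop:main} with $E=X\setminus X_1$ would contradict
maximality.

To prove (c), let $f\colon A\to\Rug_Q$ be a bi-Lipschitz embedding of a compact
set. Almost every $x\in A$ is a density point of $A$ such that $f(x)$ is a
density point of $f(A)$ in $\Rug_Q$. Suppose that $(X,d/r_n,x)$ converges to
$Z$, with $r_n\to0$. By density and Ahlfors regularity, $(A,d/r_n,x)$ also
converges to $Z$. Likewise $(f(A),d_Q/r_n,f(x))$ converges to $\Rug_Q$. Along a
subsequence, $f$ converges to a bi-Lipschitz map of $Z$ onto $\Rug_Q$.
\end{proof}

\begin{corollary}\label{cor:posmod}
If $X$ carries a family of nonconstant paths of positive $Q$-modulus, then some
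tangent of $X$ is bi-Lipschitz equivalent to $\Rug_Q$.
\end{corollary}

\begin{proof}
If $\mu(X_1)=0$, then the rectifiable paths with positive length in $X_1$ have
modulus zero. By Theorem~\ref{thm:rect}(b), the family of all nonconstant paths
would then have modulus zero. So $\mu(X_1)>0$, and (c) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tangent}]
Suppose that $\Cdim X=Q$. The weak tangent given by Theorem~\ref{thm:KL} is an
Ahlfors $Q$-regular, LLC surface, by \ref{T1} and \ref{T3}. By
Corollary~\ref{cor:posmod}, one of its tangents is bi-Lipschitz equivalent to
$\Rug_Q$. By \ref{T1}, this is a weak tangent of $X$.

Conversely, a weak tangent that is bi-Lipschitz equivalent to $\Rug_Q$ contains
a domain with a nonconstant $Q'$-dominated function. Corollary~\ref{cor:lower}
gives $\Cdim X\ge Q$.
\end{proof}

\section{The conjugate exponent}\label{sec:conj}

In this section we prove Theorem~\ref{thm:conj}. Corollary~\ref{cor:lower}
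gives one inequality, and the other is the following statement.

\begin{theorem}\label{thm:exist}
Let $X$ be a compact, doubling, LLC surface, and let $1<p<\Cdim X$. Then a
domain in some weak tangent of $X$ carries a nonconstant $p'$-dominated
function.
\end{theorem}

We normalize $\diam X=1$ and recall the combinatorial modulus. Fix
$a,\kappa>1$, and for each $n\ge0$ a maximal $a^{-n}$-separated set
$V_n\subset X$. A \emph{chain} in $V_n$ is a finite sequence of distinct points
of $V_n$ in which the balls of radius $\kappa a^{-n}$ about consecutive points
intersect. For $x\in V_n$, let $\Gamma_k(x)$ be the set of chains in $V_{n+k}$
that start in $B(x,a^{-n})$ and end outside $B(x,2a^{-n})$. Its modulus
$\Mod_p\Gamma_k(x)$ is the minimum of $\sum_y\rho(y)^p$ over the functions
$\rho\colon V_{n+k}\to[0,\infty)$ whose sum along every chain of $\Gamma_k(x)$
is at least $1$. Set
\[
M_k(p)=\sup_{n\ge0}\ \max_{x\in V_n}\ \Mod_p\Gamma_k(x).
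\]
This is finite because $X$ is doubling.

\begin{theorem}[\cite{CP13}; see also \cite{Mur23}]\label{thm:CP}
For suitable $a$ and $\kappa$, which we fix from now on,
\[
\Cdim X=\inf\big\{p>0:\ \liminf_{k\to\infty}M_k(p)=0\big\}.
\]
\end{theorem}

Fix $1<p<\Cdim X$, so that $\liminf_kM_k(p)>0$. Then there are $C_1\ge1$ and
infinitely many $k$ such that
\begin{equation}\label{eq:record}
0<\max_{1\le j\le k}M_j(p)\le C_1M_k(p).
\end{equation}
This is clear if the sequence is bounded. Otherwise, use the indices at which
it reaches a new maximum. Until the last step of the proof we work with one
large $k$ satisfying \eqref{eq:record}. All constants are independent of $k$.

Choose $n$ and $x\in V_n$ with $M:=\Mod_p\Gamma_k(x)\ge M_k(p)/2$. Write
\[
r=a^{-n},\qquad m=n+k,\qquad\e=a^{-m}.
\]
For a probability measure $P$ on the finite set $\Gamma_k(x)$, let $w(y)$ be
the probability that the chain contains $y\in V_m$. By the minimax theorem,
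\[
\min_P\|w\|_{p'}=\max_{\rho\ge0,\ \|\rho\|_p\le1}\ \min_{c\in\Gamma_k(x)}\
\sum_{y\in c}\rho(y)=M^{-1/p}.
\]
Fix a minimizing $P$. Then
\[
\nu=M^{p'/p}\sum_{y\in V_m}w(y)^{p'}\delta_y
\]
is a probability measure on $X$. For each chain $c$, use the LLC condition to
choose a path $\gamma_c$ that visits the points of $c$ in order, has the same
endpoints, and stays within distance $2\kappa L\e$ of $c$. For a compact or
open set $S\subset X$, put
\[
H(S)=P(\gamma_c\text{ meets }S).
\]
The set function $H$ is monotone and subadditive.

\begin{lemma}\label{lem:upper}
Let $z\in X$ and $20a\kappa L\e\le t\le r/40$. Then
\begin{align}
H(B(z,t))&\le C\,\nu\big(B(z,7t)\setminus B(z,4t)\big)^{1/p'},\label{eq:H1}\\
H(B(z,t))&\le C\Big(\log\frac r{20t}\Big)^{-1/p'}.\label{eq:H2}
\end{align}
\end{lemma}

\begin{proof}
We prove \eqref{eq:H1} in the larger range $t\le r/20$. Let $T$ be the annulus
in \eqref{eq:H1}, and choose $j$ with $t/(10a)<a^{-j}\le t/10$. Then $n<j<m$.

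Suppose that $\gamma_c$ meets $B(z,t)$. Then $c$ has a point in $B(z,2t)$. It
also has a point outside $B(z,10t)$, since its endpoints are more than $r$
apart. Its steps are shorter than $t/10$, so it has a point $y$ with
$5t\le d(z,y)\le6t$. Choose $x'\in V_j$ with $d(x',y)<a^{-j}$, and follow $c$
from $y$ until it first leaves $B(x',2a^{-j})$. This gives a chain in
$\Gamma_{m-j}(x')$ that is contained in $T$.

By doubling, $V_j\cap B(z,7t)$ has at most $N$ points, where $N$ is a constant.
Let $\rho$ be the sum of the extremal functions for $\Gamma_{m-j}(x')$ over
these points $x'$. By \eqref{eq:record}, $\|\rho\|_p\le N(2C_1M)^{1/p}$. We
have shown that $\sum_{y\in c\cap T}\rho(y)\ge1$ whenever $\gamma_c$ meets
$B(z,t)$. Taking expectations and using H\"older's inequality,
\[
H(B(z,t))\le\sum_{y\in V_m\cap T}\rho(y)w(y)
\le N(2C_1M)^{1/p}M^{-1/p}\nu(T)^{1/p'}.
\]
This is \eqref{eq:H1}.

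To obtain \eqref{eq:H2}, consider the radii $2^it\le r/20$, $i\ge0$. There are
at least $\log_2(r/(20t))$ of them, and the corresponding annuli are disjoint.
Apply \eqref{eq:H1} to the annulus of least $\nu$-measure.
\end{proof}

Fix a constant $\theta\le1/(50L^3)$ with $11L^2\theta<r_0$. For $z\in X$ and
$y\in B(z,10L\theta r)$, define
\[
v_z(y)=\inf\big\{H(\sigma):\ \sigma\text{ is a path in }B(z,10L^2\theta r)
\text{ from }z\text{ to }y\big\}.
\]
Such paths exist by the LLC condition. By concatenating paths we see that, for
$y,y'\in B(z,10L\theta r)$,
\begin{equation}\label{eq:vz}
|v_z(y)-v_z(y')|\le H(B(y,Lt))\quad\text{if }d(y,y')<t\le\theta r.
\end{equation}
The next lemma is where the topology of $X$ is used.

\begin{lemma}\label{lem:nonconst}
There are a constant $c_0>0$ and points $z,z'$ with $d(z,z')<3\theta r$ and
$v_z(z')\ge c_0$.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be a maximal $\theta r$-separated subset of $B(x,2r)$. The
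number of pairs $z,z'\in\mathcal Z$ with $d(z,z')<3\theta r$ is at most a
constant $N$. Suppose that $v_z(z')<1/N$ for every such pair, and choose paths
$\sigma_{zz'}$ from the definition of $v_z(z')$ with $H(\sigma_{zz'})<1/N$.
Then some $\gamma_c$ avoids all of them. Let $b_0\in B(x,r)$ and
$b_1\notin B(x,2r)$ be its endpoints. The mod $2$ intersection number with
$\gamma_c$ is a homomorphism
\[
\iota\colon H_1(X\setminus\{b_0,b_1\};\mathbb Z/2)\to\mathbb Z/2,
\]
and it vanishes on cycles disjoint from $\gamma_c$.

Triangulate $X$ by triangles of diameter less than $\theta r$. Let $J$ be the
mod $2$ boundary of the sum of the triangles that meet $\overline B(x,3r/2)$.
The point $b_0$ is interior to the union of these triangles and $b_1$ lies
outside it, so $\iota(J)=1$. Every point of $J$ is at distance more than
$2r/5$ from $b_0$ and $b_1$.

For each vertex $y$ of $J$, choose $z(y)\in\mathcal Z\cap B(y,\theta r)$ and a
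path from $y$ to $z(y)$ in $B(y,L\theta r)$. Replace each edge $yy'$ of $J$ by
$\sigma_{z(y)z(y')}$. The result is a cycle $J'$ disjoint from $\gamma_c$. The
difference $J-J'$ is a sum of loops, one for each edge $yy'$, and this loop
lies in $B(y,11L^2\theta r)$. It is therefore contractible in
$B(y,11L^3\theta r)$, which contains neither $b_0$ nor $b_1$. Hence
$\iota(J')=\iota(J)=1$, a contradiction. So we can take $c_0=1/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
We now let $k\to\infty$ through indices satisfying \eqref{eq:record}, and write
$r_k$, $\e_k$, $\nu_k$, $z_k$, $z_k'$ and $v_k=v_{z_k}$ for the objects
constructed above. Note that $\e_k/r_k\to0$. After passing to a subsequence,
$(X,d/r_k,z_k)$ converges to a weak tangent $(Z,z)$, the points $z'_k$ converge
to a point $z'$, and the measures $\nu_k$ converge weakly on bounded sets to a
measure $\nu$ of mass at most $1$.

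The functions $v_k$ take values in $[0,1]$. By \eqref{eq:vz} and
\eqref{eq:H2} they are asymptotically equicontinuous in the rescaled metrics.
So a further subsequence converges to a continuous function $v$ on
$B(z,10L\theta)$. We have $v(z)=0$, by \eqref{eq:H2} applied to the constant
path, and $v(z')\ge c_0$ by Lemma~\ref{lem:nonconst}.

Let $U$ be the component of $B(z,10L\theta)$ containing $z$. It is a domain by
\ref{T3}. It contains $z'$, because paths from $z_k$ to $z_k'$ in
$B(z_k,3L\theta r_k)$ subconverge to a continuum in $\overline B(z,3L\theta)$.
Thus $v$ is nonconstant on $U$. Finally, \eqref{eq:vz} and \eqref{eq:H1} give,
in the limit,
\[
\osc_Bv\le2C\,\nu(8LB)^{1/p'}
\]
for all balls $B$ of radius less than $\theta$ with $8LB\subset U$. So $v$ is
$p'$-dominated by a multiple of $\nu|_U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
The number $Q=\Cdim X$ is finite \cite[Theorem 14.16]{Hei01} and at least $2$.
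Theorem~\ref{thm:exist} gives $q(X)\le p'$ for all $1<p<Q$, and
Corollary~\ref{cor:lower} gives $q(X)\ge Q'$.
\end{proof}

\section{Applications and examples}\label{sec:exm}

We will use the fact that quasisymmetric maps preserve the horizontal lines of
the rug. For global maps this is well known \cite{SX12}. Dominated functions
give a short proof of the local version.

\begin{lemma}\label{lem:horizontal}
Let $Q>2$. A quasisymmetric homeomorphism $f$ between open subsets of $\Rug_Q$
maps horizontal segments to horizontal segments.
\end{lemma}

\begin{proof}
Let $[s,s']\times I$ be a compact rectangle in the domain of $f$, and let $v$
be the second coordinate of $f$. By Lemma~\ref{lem:inv}, $v$ is $Q'$-dominated
on a neighborhood of the rectangle. Cover the rectangle by a grid of at most
$C\e^{-Q}$ boxes $T_i$ with sides $\e$ and $\e^{Q-1}$. As in
Lemma~\ref{lem:dim}, H\"older's inequality gives $\sum_i\osc_{T_i}v\le C/\e$.
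Therefore
\[
\int_I|v(s,y)-v(s',y)|\,dy\le\e^{Q-1}\sum_i\osc_{T_i}v\le C\e^{Q-2}.
\]
Letting $\e\to0$ shows that $v(s,\cdot)=v(s',\cdot)$ on $I$.
\end{proof}

\subsection{Self-similar surfaces}

A compact surface $X$ is \emph{quasi-self-similar} if there are $\eta$ and
$c>0$ such that every ball admits an $\eta$-quasisymmetric embedding into $X$
whose image has diameter at least $c$. We call $X$ \emph{repetitive} if each
point has a neighborhood that embeds quasisymmetrically into every nonempty
open subset of $X$. Boundary spheres of hyperbolic groups have both properties.

\begin{corollary}\label{cor:self}
Let $X$ be a compact, doubling, LLC, quasi-self-similar surface that attains
its conformal dimension $Q$. If $Q>2$, then some nonempty open subset of $X$ is
quasisymmetric to an open subset of $\Rug_Q$. If $X$ is also repetitive and has
nonzero Euler characteristic, then $Q=2$.
\end{corollary}

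If $X$ is a sphere and $Q=2$, then $X$ is quasisymmetric to the round sphere by
\cite{BK02}.

\begin{proof}
Let $Q>2$. Quasisymmetric maps between compact surfaces preserve the LLC
condition. So, by Theorem~\ref{thm:tangent} and \ref{T2}, some weak tangent
$Z=\lim(X,d/r_n,x_n)$ is quasisymmetric to $\Rug_Q$. The embeddings of the
balls $B(x_n,r_n)$ are equicontinuous in the rescaled metrics, and their images
have diameter at least $c$. They subconverge to a quasisymmetric embedding of
the open unit ball of $Z$ into $X$. Its image is open, by invariance of domain.

If $X$ is repetitive, it follows that every point of $X$ has a quasisymmetric
chart with values in $\Rug_Q$. By Lemma~\ref{lem:horizontal}, these charts
define a topological foliation of $X$ without singularities. By Kneser's
theorem \cite{HH86}, a closed surface with such a foliation has Euler
characteristic zero.
\end{proof}

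\subsection{Homogeneous planes}

Let $X$ be a doubling surface homeomorphic to $\R^2$. We say that $X$ is
\emph{quasisymmetrically homogeneous} if there are $\eta$ and $C$ such that,
for all $x,y\in X$ and $r,s>0$, some $\eta$-quasisymmetric homeomorphism $f$ of
$X$ satisfies $f(x)=y$ and $s/C\le\diam f(B(x,r))\le Cs$. Here we obtain a
global parametrization.

\begin{corollary}\label{cor:hom}
A doubling, LLC, quasisymmetrically homogeneous plane that attains its
conformal dimension $Q$ is quasisymmetric to $\Rug_Q$.
\end{corollary}

\begin{proof}
By homogeneity, the LLC condition holds with $r_0=\infty$, and in this form it
is preserved by quasisymmetric maps. Also, every weak tangent
$\lim(X,d/r_n,x_n)$ is quasisymmetric to $X$. Indeed, take a subsequential
limit of homeomorphisms that send $x_n$ to a fixed point and $B(x_n,r_n)$ to a
set of diameter comparable to $1$.

Let $Y$ be an Ahlfors $Q$-regular space quasisymmetric to $X$. By \ref{T2}, all
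weak tangents of $Y$ are quasisymmetric to $X$, so they are LLC surfaces. By
Theorem~\ref{thm:KL}, Corollary~\ref{cor:posmod} and \ref{T1}, one of them is
bi-Lipschitz equivalent to $\Rug_Q$.
\end{proof}

We have not been able to remove the attainment hypothesis.

\begin{question}
Is every doubling, LLC, quasisymmetrically homogeneous plane of conformal
dimension $Q>2$ quasisymmetric to $\Rug_Q$?
\end{question}

\subsection{A rug folded into a sphere}

The integer translations and the map $z\mapsto-z$ generate a discrete group of
isometries of $\Rug_Q$. The quotient $X$ is a sphere, locally isometric to
$\Rug_Q/\{\pm1\}$. It is Ahlfors $Q$-regular and LLC. It is quasi-self-similar,
because the similarities $(x,y)\mapsto(tx,t^{Q-1}y)$ descend to
$\Rug_Q/\{\pm1\}$. Since $\Rug_Q$ is a tangent of $X$, we have $\Cdim X=Q$.
Thus every value $Q>2$ occurs in Corollary~\ref{cor:self}, and repetitivity
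cannot be dropped from its second assertion. For $Q=1+\log3/\log2$, this is the
Latt\`es-type sphere of \cite{HP09}.

\subsection{A weighted rug with no bi-Lipschitz charts}

Let $Q>2$, let $(t_j)_{j\ge1}$ enumerate the rationals, and set
\[
\omega(y)=\sum_j2^{-j}|y-t_j|^{-1/2}.
\]
The average of $\omega$ over any interval $I$ is at most $C\inf_I\omega$,
because this holds for each term with the same $C$. So the measure
$d\nu=\omega(y)\,dx\,dy$ is doubling on $\Rug_Q$. As in \cite{DS90}, for
$r=d_Q(z,z')$ put
\[
\Delta(z,z')=\nu\big(B(z,r)\cup B(z',r)\big)^{1/Q},\qquad
d_\omega(z,z')=\inf\sum_i\Delta(z_{i-1},z_i),
\]
where the infimum is over finite sequences from $z$ to $z'$.

We check that $d_\omega$ is comparable to $\Delta$. Let $B=B(z,r)$, and stop a
given sequence at its first point outside $B$. If the last step has
$d_Q$-length at least $r$, then by doubling this step alone contributes a fixed
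multiple of $\Delta(z,z')$. Otherwise all the balls involved lie in $4B$, and
the sum is at least a fixed multiple of $r(\inf_{4B}\omega)^{1/Q}$. This is
again at least a fixed multiple of $\Delta(z,z')$.

It follows that $X=(\R^2,d_\omega)$ is Ahlfors $Q$-regular and that the
identity $\Rug_Q\to X$ is quasisymmetric \cite[Chapter 14]{Hei01}. In
particular, $X$ is LLC and $\Cdim X=Q$.

\begin{proposition}
No nonempty open subset of $X$ is bi-Lipschitz equivalent to an open subset of
$\Rug_Q$.
\end{proposition}

\begin{proof}
Such a map is quasisymmetric with respect to $d_Q$. By
Lemma~\ref{lem:horizontal} it sends horizontal segments to horizontal segments.
So every compact horizontal segment in its domain has finite $d_\omega$-length.
But two points on the line $y=t_j$ at Euclidean distance $\e$ have
$d_\omega$-distance at least $c_j\e^{(Q+1)/(2Q)}$, where $c_j>0$. The exponent
is less than $1$, so every segment of this line has infinite length. These
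lines are dense, and we have a contradiction.
\end{proof}

\end{document}
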